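\documentclass[11pt,reqno]{amsart}
\usepackage[left=3.2cm,right=3.2cm,bottom=4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem*{rmk}{Remark}
\newtheorem*{ex}{Example}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Flows from piecewise smooth hypersurfaces]{Existence of smooth mean curvature flows from piecewise smooth hypersurfaces}
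\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundary of every compact curved polyhedron of class $C^1$ in $\R^n$, $n\le7$, is the initial value of a smooth embedded mean curvature flow with $|A|^2\le C/t$. The singular set may have strata of all dimensions up to $n-2$, and the tangent cone may vary along them. This settles Ilmanen's resolution problem, originally posed for point singularities, in the piecewise smooth category. We also show that for $n\ge4$ the outer flow, which is the flow used at isolated singularities, can be singular at arbitrarily small times. Our flow is obtained instead by switching between different self-expanders along each stratum.
\end{abstract}

\maketitle

\section{Introduction}
Mean curvature flow is the gradient flow of the area of hypersurfaces. We work with the regions that the hypersurfaces enclose. By a \textbf{domain} we mean a closed subset of Euclidean space which is a smooth submanifold with boundary of full dimension, possibly disconnected. It is \textbf{$r$-regular} if each boundary point is touched by a ball of radius $r$ from inside and by one from outside. Let $K\subset\R^n$ be a compact set which is the closure of its interior. We say that compact domains $\Omega_t$, $0<t\le T$, form a \textbf{smooth mean curvature flow} starting from $K$ if
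\begin{itemize}
\item the hypersurfaces $M_t=\p\Omega_t$ move smoothly by their mean curvature vector;
\item $M_t\to\p K$ in the Hausdorff distance as $t\to0$;
\item $\Omega_t\to K$ in $L^1$ as $t\to0$.
\end{itemize}

A basic problem is to decide which singularities of $\p K$ the flow can remove at once. Ecker and Huisken \cite{EH} treated hypersurfaces which are locally Lipschitz graphs. Ilmanen \cite[Problem 16]{IlmanenProblems} conjectured that point singularities can be resolved. Chodosh, Daniels-Holgate and Schulze \cite{CDS} proved this for isolated singularities modeled on smooth cones, when $3\le n\le7$. The most common singularities, however, are edges and corners, and these are not isolated. For them the problem takes the following form.

\begin{question}
Let $\p K$ be piecewise smooth. Is there a smooth mean curvature flow starting from $K$?
\end{question}

We know of no general answer in the literature. In this paper we give a positive one for $n\le7$, with no hypothesis on the tangent cones or on the way they vary.

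\begin{thm}\label{thm:main}
Suppose $2\le n\le7$. For any curved polyhedron $K\subset\R^n$ there is a smooth mean curvature flow $\Omega_t$ starting from $K$. For some $c>0$ each $\Omega_t$ is $c\sqrt t$-regular, and in particular $|A|^2\le C/t$. As $t\to0$, the area measure of $M_t$ converges to that of $\p K$, and $M_t\to\p K$ locally in $C^1$ along the open $(n-1)$-dimensional faces.
\end{thm}

Here a \textbf{curved polyhedron} is a set $K=f(P)$, where $P$ is a finite union of $n$-simplices of a locally finite triangulation of $\R^n$, and $f$ is a bi-Lipschitz homeomorphism of $\R^n$ which is $C^1$ on each closed simplex. The boundary $\p K$ need not be locally a graph, or even a topological manifold.

The flow used in \cite{CDS} is the \textbf{outer flow}, that is, the boundary of the level set flow $F_t(K)$. Our second result shows that it cannot be used to prove Theorem \ref{thm:main}.

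\begin{thm}\label{thm:outer}
For every $n\ge4$ there is a curved polyhedron $K=f(P)\subset\R^n$, with $f$ a $C^\infty$ diffeomorphism, such that $F_t(K)$ is not a smooth mean curvature flow on any interval $(0,T]$.
\end{thm}

To explain the difficulty, recall that a hypersurface $\Sigma$ is a \textbf{(self-)expander} if $\sqrt t\,\Sigma$ moves by mean curvature. With $\nu$ the outward normal and $H=\operatorname{div}_\Sigma\nu$, the equation is
$$H+\tfrac12\,y\cdot\nu=0 .$$
Its solutions are the critical points of the weighted area
$$\mathbf E(\Sigma)=\int_\Sigma e^{|y|^2/4}.$$
One expects a flow from $K$ to be modeled, near each point, on an expander coming out of the tangent cone. Along a stratum of positive dimension one therefore needs a whole family of expanders. But a cone may have several expanders, and a given one may cease to exist when the cone is changed slightly.

\begin{ex}
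Consider the double pyramids
$$C_s=\{x\in\R^3:\max(|x_1|,|x_2|)\le s|x_3|\}.$$
There is a threshold $s_*$ such that the two halves of $C_s$ separate under the level set flow when $s<s_*$, and stay joined by a neck when $s>s_*$. Take an edge in $\R^4$ with cross-sections $C_{s(z)}$, where $s(z)-s_*$ changes sign infinitely often. The outer flow then has more and more necks as $t\to0$. This is the set in Theorem \ref{thm:outer}.
\end{ex}

We do not look for a continuous family of expanders. We cut each stratum into small cells, choose an expander on each cell separately, and treat the walls between cells as new singular strata. For this to work, the choices must tolerate a perturbation of the data whose size is independent of the number of cells. This is the content of the next theorem, from which Theorem \ref{thm:main} follows. An $n$-simplex is called \textbf{$\theta$-fat} if its volume is at least $\theta$ times the $n$-th power of its diameter.

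\begin{thm}\label{thm:uniform}
For $2\le n\le7$ and $\theta>0$ there are $\eps,c>0$, depending only on $n$ and $\theta$, with the following property. Let $\cT$ be a finite simplicial complex in $\R^n$ whose $n$-simplices are $\theta$-fat, and let $P$ be a union of $n$-simplices of $\cT$ lying in the interior of $|\cT|$. If $g:\R^n\to\R^n$ satisfies $\Lip(g-\mathrm{id})\le\eps$, then there is a smooth mean curvature flow of $c\sqrt t$-regular domains starting from $g^{-1}(P)$.
\end{thm}

\begin{rmk}
The sets in Theorem \ref{thm:uniform} need not have tangent cones. On the other hand, the tangent cones of a curved polyhedron are polyhedral, so Theorem \ref{thm:main} complements the existence result of \cite{CDS} and does not contain it. We do not treat cusps, and we make no claim of uniqueness. The bound $n\le7$ is used only for the regularity of area minimizing boundaries.
\end{rmk}

\subsection{Related history on flows from singular initial data}
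Weak solutions exist from every closed set, by the level set method of Evans and Spruck \cite{ES} and Y.-G. Chen, Giga and Goto \cite{CGG}; see also Ilmanen \cite{IlmanenMemoir}. Besides \cite{EH,CDS}, short time smoothness is known for sufficiently flat Reifenberg sets, by Hershkovits \cite{Hershkovits}. Expanders have been used to resolve isolated singularities by Ilmanen, Neves and Schulze \cite{INS} for networks, by Begley and Moore \cite{BM} for Lagrangians, and by Gianniotis and Schulze \cite{GS} for Ricci flow. Lavoyer \cite{Lavoyer} treated Ricci flow from conical singularities along a closed curve, under a curvature assumption on the cone.

The construction of expanders by minimizing $\mathbf E$ is due to Ilmanen \cite{IlmanenLectures} and was carried out by Q. Ding \cite{Ding}. Z. Wang \cite{ZWang} treated singular mean convex cones, and Bernstein and L. Wang \cite{BW} studied the space of expanders with regular cones. Double cones with several expanders appear in the work of Angenent, Chopp and Ilmanen \cite{ACI} and Helmensdorfer \cite{Helm}.

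\subsection{Sketch of proofs}
We build an inner and an outer barrier whose curvature is at most $C/\sqrt t$, whose distance from each other is at most $\delta\sqrt t$, and whose speeds differ from the mean curvature by a margin $\eps_0/\sqrt t$. When $\delta$ is small, a flow between them cannot become singular. The margin lets the barriers survive a small Lipschitz change of coordinates. Trapping a flow by barriers close to a stable expander is also the method of \cite{CDS}.

The barriers are built by induction on the codimension of the simplices. In the space normal to a simplex, the previous steps supply barriers near infinity, and we must fill them in. We show by compactness that this is possible whenever the given barriers are close enough to each other. In the limit they coincide, and we fill them in by a minimizer of $\mathbf E$. This minimizer may be degenerate. An analytic Lyapunov--Schmidt reduction, as in Simon \cite{SimonAsymptotics}, shows that it either has strict barriers on both sides or lies in an arc of minimizers. We exclude the arc by an extremal volume argument going back to Tomi \cite{Tomi}. The energy of nearby graphs is measured by the relative entropy, for which see Deruelle and Schulze \cite{DS}.

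The correction attached to a simplex decays exponentially away from it, so the corrections can simply be added. An expander is likewise patched into a compact problem at an exponentially small cost by X. Li \cite{Li}, for harmonic map flow.

\subsection{Organization of paper}
Section \ref{sec:prelim} collects the results we quote and shows that a flow between close barriers is smooth. Section \ref{sec:expanders} contains the filling step. We prove Theorems \ref{thm:uniform} and \ref{thm:main} in Section \ref{sec:flows}, and Theorem \ref{thm:outer} in Section \ref{sec:outer}.

\section{Preliminaries}\label{sec:prelim}
We begin with two standard regularity results.

\begin{prop}\label{prop:regularity}\leavevmode
\begin{enumerate}
\item (Ecker--Huisken \cite{EH}) If a smooth properly embedded mean curvature flow in $\R^n$ satisfies $|A|\le C_0$ on a time interval of length $\tau$, then $|\nabla^jA|\le C(j,n,C_0,\tau)$ at the end of the interval.
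\item (See \cite{Giusti,SimonGMT}) Let $2\le k\le7$. A set which locally minimizes perimeter for a smooth metric on an open subset of $\R^k$ agrees almost everywhere with a domain. A sequence of such sets, for smoothly converging metrics, has a subsequence converging to a minimizer, and the boundaries converge smoothly with multiplicity one.
\end{enumerate}
\end{prop}

We call a domain $E\subset\R^k$ \textbf{minimizing} if it minimizes $\mathbf E(\p E)$ under compactly supported changes. Part (2) applies to such domains, because $\mathbf E$ is the area for the metric $e^{|y|^2/(2k-2)}\delta_{ij}$.

Suppose $E$ is $r$-regular and $\Sigma=\p E$ is an expander. By part (1), $A$ and $y\cdot\nu=-2H$ have bounded derivatives of all orders on $\Sigma$. Likewise the signed distance to $\sqrt t\,\Sigma$ has bounded space-time derivatives of all orders within distance $r/2$ of $\sqrt t\,\Sigma$, for $1\le t\le2$. These bounds depend only on $k$, $r$ and the order. Signed distances are taken positive inside.

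\subsection{Profiles and barriers}
For a function $\Phi(x,t)$ and a unit vector $m$, put
$$\cP_m[\Phi]=\p_t\Phi-\Delta\Phi+D^2\Phi(m,m).$$
Along a mean curvature flow $M_t$ with normal $\nu$ we have
\begin{equation}\label{eq:heat}
\Big(\frac{d}{dt}-\Delta_{M_t}\Big)\Phi=\cP_\nu[\Phi].
\end{equation}
To a function $\varphi$ on $\R^k$ we associate $\hat\varphi(x,t)=\sqrt t\,\varphi(x/\sqrt t)$, and we set
$$\cN_m[\varphi]=\cP_m[\hat\varphi](\cdot,1)=\tfrac12(\varphi-y\cdot D\varphi)-\Delta\varphi+D^2\varphi(m,m).$$
We omit $m$ when it is the normalized gradient of the function. On the boundary of $\{\varphi\ge0\}$, where $D\varphi\neq0$,
\begin{equation}\label{eq:geometric}
\cN[\varphi]=|D\varphi|\,\big(H+\tfrac12\,y\cdot\nu\big).
\end{equation}
We use a norm and a pointwise quantity:
$$\|\varphi\|=\|\hat\varphi\|_{W^{4,\infty}(\R^k\times(1,2))},\qquad[\varphi]=|\varphi|+|D\varphi|+|D^2\varphi|+|y\cdot D\varphi|.$$
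Note that $\|\varphi_1\varphi_2\|\le C\|\varphi_1\|\|\varphi_2\|$.

\begin{lem}\label{lem:calculus}
Let $\Lambda\ge1$ and $\|\varphi\|\le\Lambda$. The following hold with constants depending only on $k$ and $\Lambda$.
\begin{enumerate}
\item If $|\hat\varphi|\le\kappa$ on $B_1(y)\times(1,2)$, then the derivatives of $\hat\varphi$ of order at most three are bounded there by $C\kappa^{1/4}$. In particular $[\varphi](y)\le C\kappa^{1/4}$.
\item At a point where $|D\varphi|\ge1/\Lambda$ and $|De|\le1/(2\Lambda)$,
$$\cN[\varphi+e]=\cN[\varphi]-\tfrac12\,y\cdot De+O(|e|+|De|+|D^2e|).$$
\item If $|D\varphi|\ge1/\Lambda$ on $\{|\varphi|\le1/\Lambda\}$, then each $y$ in this set lies within $\Lambda|\varphi(y)|$ of a zero $y'$ of $\varphi$ with $|\cN[\varphi](y)-\cN[\varphi](y')|\le C|\varphi(y)|$.
\item Suppose that at some point $\varphi=w>0$, $|Dw|\le\Lambda w$, and $D(\varphi-w)$ is a multiple of $m$. If $\varphi<1/\Lambda$ at that point, suppose also that $|D\varphi|\ge1/\Lambda$ and $\cN[\varphi]\le2\Lambda w$ there. Then $\cN_m[\varphi]\le Cw$ at the point.
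\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the interpolation inequality. For (2), note that $\cN_m$ is linear and that the normalized gradient changes by $O(|De|)$. For (3), follow the gradient line through $y$; along it $\cN[\varphi]$ has bounded derivative. In (4), if $w\ge1/(2\Lambda^2)$ we use $|\cN_m[\varphi]|\le C$. Otherwise $m$ is within $Cw$ of $\pm D\varphi/|D\varphi|$.
\end{proof}

\begin{defn}
Functions $\varphi^-\le\varphi^+$ on $\R^k$ form a \textbf{$(\Lambda,\eps)$-pair} if $\|\varphi^\pm\|\le\Lambda$ and
\begin{equation}\label{eq:pair}
|D\varphi^\pm|\ge1/\Lambda,\qquad\pm\cN[\varphi^\pm]\ge\eps-\Lambda|\varphi^\pm|\qquad\text{on }\{|\varphi^\pm|\le1/\Lambda\}.
\end{equation}
They form a \textbf{$(\Lambda,\eps)$-pair at infinity} if \eqref{eq:pair} is required only for $|y|\ge\Lambda$, and with $\eps$ replaced by $\eps-\Lambda e^{-|y|/\Lambda}$.
\end{defn}

By \eqref{eq:geometric}, a pair gives an inner barrier $\sqrt t\,\{\varphi^-\ge0\}$ and an outer barrier $\sqrt t\,\{\varphi^+\ge0\}$.

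\subsection{Flows between two barriers}
The next lemma reduces the existence of a smooth flow to the construction of barriers.

\begin{lem}\label{lem:between}
For each $\Lambda\ge1$ there are $\delta_*,c>0$, depending only on $n$ and $\Lambda$, with the following property. Let $\Psi^\pm\in C^3(\R^n\times(0,T])$ be negative outside a fixed ball, and suppose that
\begin{enumerate}
\item $|D^i\Psi^\pm|\le\Lambda t^{(1-i)/2}$ for $0\le i\le3$, and $|D\Psi^\pm|\ge1/\Lambda$ where $|\Psi^\pm|\le\sqrt t/\Lambda$;
\item $0\le\Psi^+-\Psi^-\le\delta_*\sqrt t$;
\item $\pm\cP[\Psi^\pm]>0$ where $\Psi^\pm=0$.
\end{enumerate}
Then there are $c\sqrt t$-regular domains $\Omega_t$, $0<t\le T$, whose boundaries move smoothly by mean curvature, such that $\{\Psi^-(\cdot,t)\ge0\}\subset\Omega_t\subset\{\Psi^+(\cdot,t)\ge0\}$.
\end{lem}
\begin{proof}
The functions $\Psi^\pm$ have no common zero. Such a point would minimize $\Psi^+-\Psi^-$, which would give $\cP[\Psi^+]\le\cP[\Psi^-]$.

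Fix $t_0\in(0,T)$. The zero set of $\Psi^-(\cdot,t_0)$ has $|A|\le\Lambda^2/\sqrt{t_0}$. Push it slightly outwards and smooth it. We obtain a domain $\Omega_{t_0}$ lying strictly between the barriers, with $|A|\le\frac32\Lambda^2/\sqrt{t_0}$ and $\p_\nu\Psi^-<0$ on its boundary. Let $\Omega_t$ be its smooth evolution and $M_t=\p\Omega_t$. By \eqref{eq:heat} and (3), there is no first time at which $\Psi^-$ or $\Psi^+$ vanishes on $M_t$. So $\Omega_t$ stays between the barriers, and $u=\Psi^-|_{M_t}$ satisfies $|u|\le\delta_*\sqrt t$.

As long as $|A|\le2\Lambda^2/\sqrt t$, the identity
\begin{equation}\label{eq:hessian}
\nabla^2u=D^2\Psi^-|_{TM_t}-(\p_\nu\Psi^-)A
\end{equation}
gives $|\nabla^2u|\le C/\sqrt t$. Interpolation along geodesics yields $|\nabla u|\le C\delta_*^{1/2}$. For small $\delta_*$ it follows, by continuity in time, that $\p_\nu\Psi^-\le-3/(4\Lambda)$.

Suppose $\max|A|$ reaches $2\Lambda^2/\sqrt t$ at a first time $t_1$. Since $(\frac d{dt}-\Delta)|A|^2\le2|A|^4$, we have $t_1\ge(1+1/C)t_0$. Proposition \ref{prop:regularity}(1) then gives $|\nabla A|\le C/t_1$, and hence $|\nabla^3u|\le C/t_1$. Interpolating again, $|\nabla^2u|\le C\delta_*^{1/3}/\sqrt{t_1}$. Now \eqref{eq:hessian} gives $|A|\le\frac32\Lambda^2/\sqrt{t_1}$ if $\delta_*$ is small, a contradiction.

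So the flow exists up to time $T$ with these bounds. Each gradient line of $\Psi^-$ in the strip $\{|\Psi^-|\le\sqrt t/\Lambda\}$ can cross $M_t$ in only one direction, so it crosses exactly once. Thus $M_t$ is a single graph over $\{\Psi^-=0\}$ with bounded slope and $|A|\le C/\sqrt t$. Hence $\Omega_t$ is $c\sqrt t$-regular. We conclude by letting $t_0\to0$ along a subsequence.
\end{proof}

\section{Existence of trapped expanders}\label{sec:expanders}
In this section we fill in a pair at infinity. It is essential that $\Lambda'$ below does not depend on $\delta$, and that $\delta'$ does not depend on the pair.

\begin{prop}\label{prop:filling}
Let $1\le k\le7$ and $\Lambda\ge1$. There is $\Lambda'=\Lambda'(k,\Lambda)$ such that for every $\delta>0$ there is $\delta'=\delta'(k,\Lambda,\delta)>0$ with the following property. Let $0<\eps\le\delta'$, and let $\psi^\pm$ be a $(\Lambda,\eps)$-pair at infinity on $\R^k$ with $\psi^+-\psi^-\le\delta'$. Then there are functions $v^\pm$ such that $\psi^\pm+v^\pm$ is a $(\Lambda',\eps)$-pair and
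$$|v^\pm|\le\Lambda'e^{-|y|/\Lambda'},\qquad0\le v^+-v^-\le\delta .$$
\end{prop}

We first study the limiting case in which the two functions coincide. Fix $\psi$ with $\|\psi\|\le\Lambda$ and
\begin{equation}\label{eq:limit}
|D\psi|\ge1/\Lambda,\quad|\cN[\psi]|\le\Lambda|\psi|+\Lambda e^{-|y|/\Lambda}\qquad\text{on }\{|y|>\Lambda,\ |\psi|<1/\Lambda\}.
\end{equation}
In this section $C$ and $c$ depend only on $k$ and $\Lambda$. For a large $R_0=R_0(k,\Lambda)$ and $b\ge0$, put
$$w_b(y)=2\Lambda e^{(R_0-|y|)/\Lambda}+b\,e^{-|y|/(2\Lambda)} .$$
Let $\cF$ be the family of minimizing domains $E$, the empty set and $\R^k$ allowed, such that
\begin{equation}\label{eq:trapped}
\psi\ge-w_0\ \text{ on }E,\qquad\psi\le w_0\ \text{ on }\R^k\setminus E .
\end{equation}

The next three lemmas are immediate when $k=1$. In that case $|y\psi'|\le C$ and \eqref{eq:limit} force $|\psi|\ge1/\Lambda$ for $|y|\ge C$. The only member of $\cF$ is $\emptyset$, $\R$ or a half-line ending at $0$, according to the signs of $\psi$ at $\pm\infty$, and in Lemma \ref{lem:strict} one takes $u_s^\pm=\pm s$. We assume $k\ge2$ in their proofs.

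\begin{lem}\label{lem:family}
The family $\cF$ is nonempty and compact in $L^1_{\mathrm{loc}}$. It contains every minimizing domain which satisfies \eqref{eq:trapped} with $w_0$ replaced by a constant multiple of $w_0$.
\end{lem}
\begin{proof}
Suppose $\psi=w_b$ at a point $y$, and $D(\psi-w_b)$ is a multiple of $m$ there. Then $|y|>R_0$, because $|\psi|\le\Lambda$. At $y$ we have $|Dw_b|\le w_b$, $|D^2w_b|\le Cw_b$ and $-y\cdot Dw_b\ge R_0w_b/(2\Lambda)$. Also $\cN_m[\psi]\le Cw_b$, by \eqref{eq:limit} and Lemma \ref{lem:calculus}(4). So for $R_0$ large,
\begin{equation}\label{eq:strictbarrier}
\cN_m[\psi-w_b](y)\le\Big(C-\frac{R_0}{4\Lambda}\Big)w_b(y)<0 .
\end{equation}

Let $E$ be as in the second assertion, and let $Z$ be the closure of its complement. Suppose $\psi>w_0$ somewhere on $Z$. The positive part of $(\psi-w_0)e^{|y|/(2\Lambda)}$ tends to zero at infinity in $Z$, so it attains a maximum $b>0$ at some $y\in Z$. Thus $\varphi=\psi-w_b\le0$ on $Z$, with equality at $y$. If $y$ is interior to $Z$, then $D\varphi(y)=0$ and $\cN_m[\varphi](y)\ge0$ for every $m$. If $y\in\p E$, then $D\varphi(y)$ is a multiple of $\nu$, and the expander equation gives $\cN_\nu[\varphi](y)=-\Delta_{\p E}\varphi(y)\ge0$. Both cases contradict \eqref{eq:strictbarrier}. The same argument for $-\psi$ on $E$ shows that $E\in\cF$.

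For existence, let $E_R$ minimize the weighted perimeter among sets which agree with $\{\psi\ge0\}$ outside a large ball $B_R$. The sphere $\p B_R$ is strictly mean convex for the weight. So the usual boundary barrier argument shows that $\p E_R$ meets $\p B_R$ only in $\{\psi=0\}$. The preceding argument applies to $E_R$, since a contact point has $\psi\ne0$ and therefore lies in the open ball. Hence $E_R$ satisfies \eqref{eq:trapped}. Letting $R\to\infty$ and using Proposition \ref{prop:regularity}(2), we get a member of $\cF$. Compactness follows from the same proposition.
\end{proof}

For $E\in\cF$ we write $\Sigma=\p E$. We denote by $d$ the signed distance to $\Sigma$ and by $\pi$ the nearest point projection.

\begin{lem}\label{lem:geometry}
Every $E\in\cF$ is $c$-regular. There is a function $\eta$, with the same sign as $d$, such that
$$\|\eta\|\le C,\qquad|\eta|\ge c\min(|d|,1),\qquad|\eta-\psi|\le Ce^{-|y|/\Lambda}.$$
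In particular $D\eta\cdot Dd\ge c$ near $\Sigma$, and $|D\eta|\ge c$ on $\{|\eta|\le c\}$, for a smaller $c$.
\end{lem}
\begin{proof}
On any fixed ball, minimizing domains are uniformly regular by Proposition \ref{prop:regularity}(2). Far from the origin, \eqref{eq:limit} shows that $\Gamma=\{\psi=0\}$ is a graph with bounded $W^{4,\infty}$ norm in the ball of radius $c$ around each of its points. By \eqref{eq:trapped}, the sets $E$ and $\{\psi\ge0\}$ differ there only within distance $Ce^{-|y|/\Lambda}$ of $\Gamma$.

Take $y\in\Gamma$ with $|y|$ large, and dilate by the factor $|y|$ about $y$. After division by a constant, the weight is locally bounded above and below, with bounded derivatives. The dilated sets tend to half-spaces as $|y|\to\infty$. By Proposition \ref{prop:regularity}(2), once $|y|\ge C$ the hypersurface $\Sigma$ is a single graph in $B_{1/|y|}(y)$, with $|\nabla^jA|\le C_j|y|^{j+1}$. Interpolating with the exponential bound on its distance to $\Gamma$, we see that $\Sigma$ is exponentially close to $\Gamma$ in $C^2$. Hence $E$ is $c$-regular.

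It also follows that $D\psi\cdot Dd\ge c$ in a tube $\{|d|\le c_1,\ |y|\ge C\}$. Outside the tube, and for $|y|\ge C$, we have $|\psi|\ge c$, and $\psi$ has the sign of $d$. Let $\vartheta$ be a cutoff function supported in $(-c_1,c_1)$ and equal to $1$ near $0$. Since $|\psi|\le w_0$ on $\Sigma$, the function
$$\psi-\vartheta(d)\,\psi\circ\pi$$
has the required properties for $|y|\ge C$. The bound on its norm uses the estimates for the signed distance recalled in Section \ref{sec:prelim}. We obtain $\eta$ by joining it, with a radial cutoff, to a smooth truncation of $d$.
\end{proof}

\begin{lem}\label{lem:strict}
There is $E\in\cF$ with the following property. For all small $s>0$ there are functions $u_s^-\le0\le u_s^+$ on $\Sigma$ such that $\pm(H+\frac12y\cdot\nu)>0$ on the normal graph of $u^\pm_s$, and
$$|\nabla^ju_s^\pm|\le C_E\,s\,e^{-|y|^2/16}\qquad(0\le j\le4).$$
\end{lem}
\begin{proof}
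Choose $E\in\cF$ maximizing $\int_Ee^{-|y|^2}$. At the point of a component of $\Sigma$ nearest to the origin we have $|y|=|y\cdot\nu|\le C$. So $\Sigma$ has finitely many components, and it suffices to treat one component $S$.

For a small function $u$ on $S$, let $\cQ(u)$ be the value of $H+\frac12y\cdot\nu$ on its graph. Let $J(u)$ be the area element of the graph, and put
$$\cE(u)=\int_S\Big(e^{u\,y\cdot\nu/2+u^2/4}J(u)-1\Big)e^{|y|^2/4}.$$
The bracket is $O(u^2+|\nabla u|^2)$, because $S$ is an expander with bounded curvature. The linearization of $\cQ$ at $0$ is $-L$, where
$$L=\Delta_S+\tfrac12\,y\cdot\nabla+|A|^2-\tfrac12 .$$

Let $X^q$ be the space of $u$ with $(1+|y|)^i\nabla^j(e^{|y|^2/8}u)\in L^2(S)$ for $i+j\le q$. We have
$$-e^{|y|^2/8}Le^{-|y|^2/8}=-\Delta_S+\tfrac1{16}|y|^2+V,$$
where $V$ and all its derivatives are bounded. Since $S$ is properly embedded with bounded geometry, $-L$ is self-adjoint on $X^0$ with discrete spectrum, and it is Fredholm of index zero from $X^{q+2}$ to $X^q$. Its lowest eigenvalue is simple, and is nonnegative because $E$ is minimizing. Let $\xi>0$ be the corresponding eigenfunction, normalized in $X^0$. Then $L$ is invertible on $\xi^\perp$.

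The space $X^{10}$ is a Banach algebra, and $\cQ(u)$ is an analytic expression in $u$, $\nabla u$, $\nabla^2u$ and $y\otimes\nabla u$ whose coefficients have bounded derivatives. So $\cQ$ is real analytic from a neighborhood of $0$ in $X^{12}$ to $X^{10}$. The analytic implicit function theorem gives analytic curves $u_s=s\xi+O(s^2)\in X^{12}$ and $\beta(s)\in\R$, defined for small $|s|$, with
$$\cQ(u_s)=\beta(s)\,\xi,\qquad\langle u_s,\xi\rangle_{X^0}=s .$$
The decay estimate in the statement holds for $u_s$ by the Sobolev inequality. The first variation formula gives
\begin{equation}\label{eq:reduced}
\frac d{ds}\cE(u_s)=\beta(s)(1+O(s)).
\end{equation}
Let $\chi_R$ be a standard radial cutoff, equal to $1$ on $B_R$ and to $0$ outside $B_{2R}$. Then $\cE(\chi_Ru_s)\to\cE(u_s)$ as $R\to\infty$. Since $E$ is minimizing, $\cE(u_s)\ge0$.

\begin{claim}
The function $\beta$ does not vanish identically.
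\end{claim}
\begin{proof}[Proof of Claim]
Otherwise $\cE(u_s)=0$. Let $E_s$ be the domain obtained from $E$ by moving $S$ to the graph of $u_s$. Suppose a compactly supported change lowered the weighted perimeter of $E_s$ by $\gamma>0$. For large $R$ we could make the same change with $\chi_Ru_s$ in place of $u_s$. This would be a compactly supported change of $E$ with cost $\cE(\chi_Ru_s)-\gamma<0$, which is impossible. So $E_s$ is minimizing. By the decay of $u_s$ and Lemma \ref{lem:family}, $E_s\in\cF$. But
$$\frac d{ds}\Big|_{s=0}\int_{E_s}e^{-|y|^2}=\int_S\xi\,e^{-|y|^2}>0,$$
contrary to the choice of $E$.
\end{proof}

Thus $\beta(s)=\beta_0s^l(1+O(s))$ with $\beta_0\ne0$. By \eqref{eq:reduced} and $\cE(u_s)\ge0$, the integer $l$ is odd and $\beta_0>0$. So $\cQ(u_s)$ has the sign of $s$ everywhere, and we put $u_s^\pm=u_{\pm s}$.

It remains to check the sign of $u_s$, say for $s>0$. By the mean value theorem and the decay of $u_s$, we may write $\cQ(u_s)=\mathcal L_su_s$ with
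$$\mathcal L_s=-a^{ij}\nabla^2_{ij}-\tfrac12\,y\cdot\nabla+b^i\nabla_i+b^0 .$$
Here $a^{ij}$ is positive definite, and $a^{ij},b^i,b^0$ are bounded uniformly in $s$. Since $y\cdot\nu$ is bounded, $\mathcal L_se^{-|y|}>0$ outside a ball independent of $s$. On that ball $u_s>0$ for small $s$. The function $e^{|y|}u_s$ tends to zero at infinity. If it had a negative minimum $-\mu$, then at the minimum point $\mathcal L_su_s\le-\mu\mathcal L_se^{-|y|}<0$, a contradiction. Hence $u_s\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:filling}]
The construction below yields a constant depending only on $k$ and $\Lambda$, which we take as $\Lambda'$. Suppose the assertion fails for some $\delta$. Then there are $(\Lambda,\eps_j)$-pairs at infinity $\psi_j^\pm$, with $\eps_j\to0$ and $\sup(\psi_j^+-\psi_j^-)\to0$, for which no $v^\pm$ exist. Along a subsequence, both $\psi_j^+$ and $\psi_j^-$ converge in $C^3_{\mathrm{loc}}$ to a function $\psi$ with $\|\psi\|\le\Lambda$ which satisfies \eqref{eq:limit}. Take $E$, $\eta$ and $u_s^\pm$ from Lemmas \ref{lem:geometry} and \ref{lem:strict}.

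Let $\vartheta(d)$ be a cutoff, equal to $1$ near $\Sigma$ and supported well inside the tube where $D\eta\cdot Dd\ge c$. Define
$$\eta^\pm(y)=\eta\big(y-\vartheta(d)\,(u_s^\pm\nu)(\pi(y))\big).$$
We fix $s$ so small that the following hold. The zero set of $\eta^\pm$ is the graph of $u_s^\pm$, we have $|D\eta^\pm|\ge c$ on $\{|\eta^\pm|\le c\}$, and
$$\|\eta^\pm\|\le C,\qquad|\eta^\pm-\psi|\le Ce^{-|y|/\Lambda},\qquad0\le\eta^+-\eta^-\le\delta/2 .$$
By Lemma \ref{lem:calculus}(1), $[\eta^\pm-\psi]\le Ce^{-2\lambda|y|}$ for some $\lambda=\lambda(\Lambda)\in(0,\frac1{2\Lambda})$. Let $R_1=R_1(k,\Lambda)$ be large. By \eqref{eq:geometric} and Lemma \ref{lem:calculus}(3), there is $\gamma>0$ such that
\begin{equation}\label{eq:inner}
\pm\cN[\eta^\pm]\ge\gamma\mathbf 1_{B_{R_1}}-C|\eta^\pm|\qquad\text{on }\{|\eta^\pm|\le c\}.
\end{equation}

Put $h=\exp(-\lambda\sqrt{1+|y|^2})$ and
$$v_j^\pm=\chi_R(\eta^\pm-\psi_j^\pm)\pm\alpha h,\qquad\varphi_j^\pm=\psi_j^\pm+v_j^\pm .$$
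We choose first $\alpha>0$ small, then $R>R_1+\Lambda$ large, and then $j$ large. We may write $\varphi_j^\pm=\eta^\pm\pm\alpha h+e_j^\pm$, with $e_j^\pm=(1-\chi_R)(\psi_j^\pm-\eta^\pm)$. The order of the choices allows us to assume
$$[e_j^\pm]\le\alpha h\ \text{ on }B_{2R},\qquad\Lambda e^{-|y|/\Lambda}\le\alpha h\ \text{ outside }B_R .$$
Hence $\|\varphi_j^\pm\|\le C$, and $|D\varphi_j^\pm|\ge c$ on $\{|\varphi_j^\pm|\le c\}$. For large $j$ we also have $|v_j^\pm|\le Ch$ and
$$v_j^+-v_j^-=\chi_R(\eta^+-\eta^-)-\chi_R(\psi_j^+-\psi_j^-)+2\alpha h\in[0,\delta].$$

Now let $y$ be a zero of $\varphi_j^\pm$. Note that $|Dh|+|D^2h|\le Ch$, and $-y\cdot Dh\ge\lambda|y|h/2$ for $|y|\ge1$. We apply Lemma \ref{lem:calculus}(2), using \eqref{eq:inner} in $B_{2R}$ and the hypothesis on $\psi_j^\pm$ outside. The result is
$$
\pm\cN[\varphi_j^\pm](y)\ge
\begin{cases}
\gamma-C\alpha,&|y|<R_1,\\
(\lambda|y|/4-C)\,\alpha h,&R_1\le|y|<2R,\\
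\eps_j+(\lambda|y|/4-C)\,\alpha h,&|y|\ge2R .
\end{cases}
$$
The constant $C$ here does not depend on $R_1$, so we may assume $\lambda R_1/4\ge C+1$. The first two lines are then bounded below by a positive number independent of $j$. As $\eps_j\to0$, we get $\pm\cN[\varphi_j^\pm]\ge\eps_j$ on the whole zero set for large $j$. By Lemma \ref{lem:calculus}(3), $\varphi_j^\pm$ is a $(C,\eps_j)$-pair. So $v_j^\pm$ have all the required properties, a contradiction.
\end{proof}

\section{Smooth flows from curved polyhedra}\label{sec:flows}
We now apply Proposition \ref{prop:filling} once for each simplex of $\p P$.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
For a simplex $\sigma\in\cT$, let $N_\sigma$ be the linear space orthogonal to $\sigma$, and let $\pi_\sigma$ be the orthogonal projection onto it. We identify a simplex with its set of vertices when convenient. If $\dim\tau\ge1$ and $a$ is a vertex of $\tau$, define an affine function $\ell_a^\tau$ on $\R^n$ as follows. Project $x$ orthogonally to the affine hull of $\tau$, and take the signed distance to the hyperplane of that hull spanned by the face opposite $a$, positive on the side of $a$. The projection lies in $\tau$ exactly when all the $\ell_a^\tau(x)$ are nonnegative. If $\sigma\subset\tau$ and $a\in\tau\setminus\sigma$, then $\ell^\tau_a$ vanishes on $\sigma$, and we regard it as a linear function on $N_\sigma$.

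Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. We define functions $v_\sigma^\pm$ on $N_\sigma$ by induction on the codimension $k$ of $\sigma$. Given $v_\tau^\pm$ for $\tau\supsetneq\sigma$, put
\begin{equation}\label{eq:sum}
\psi_\sigma^\pm(y)=-1+\sum_{\tau\supsetneq\sigma}v_\tau^\pm(\pi_\tau y)\prod_{a\in\tau\setminus\sigma}\zeta(\ell_a^\tau(y)),\qquad\varphi_\sigma^\pm=\psi_\sigma^\pm+v_\sigma^\pm .
\end{equation}
If $\sigma\not\subset P$ we take $v^\pm_\sigma=0$, so that $\varphi_\sigma^\pm=-1$. If $\sigma\subset P$ and $\sigma\not\subset\p P$ we take $v_\sigma^\pm=1-\psi_\sigma^\pm$, so that $\varphi_\sigma^\pm=1$. In both cases $v_\sigma^+=v_\sigma^-$. If $\sigma\subset\p P$ we shall take $v_\sigma^\pm$ from Proposition \ref{prop:filling}.

We shall arrange that $\varphi_\sigma^\pm$ is a $(\Lambda_k,\eps_0)$-pair and that
\begin{equation}\label{eq:induction}
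\|v_\sigma^\pm\|\le\Lambda_k,\qquad|v_\sigma^\pm|\le\Lambda_ke^{-|y|/\Lambda_k},\qquad0\le v_\sigma^+-v_\sigma^-\le\delta_k .
\end{equation}
The constants $\Lambda_0\le\dots\le\Lambda_n$ and $\eps_0=\delta_0\le\dots\le\delta_n$ are fixed below. For $k=0$ these properties hold with a universal $\Lambda_0$.

\begin{claim}
Let $\sigma\subset P$ have codimension $k\ge1$, and assume these properties in smaller codimension. Then there is $\tilde\Lambda_k=\tilde\Lambda_k(n,\theta,\Lambda_{k-1})$ such that $\psi_\sigma^\pm$ is a $(\tilde\Lambda_k,\eps_0)$-pair at infinity, and $\psi_\sigma^+-\psi_\sigma^-\le\tilde\Lambda_k\delta_{k-1}$. If $\sigma\not\subset\p P$, then $|\psi_\sigma^\pm-1|\le\tilde\Lambda_ke^{-|y|/\tilde\Lambda_k}$.
\end{claim}
\begin{proof}[Proof of Claim]
Constants in this proof depend only on $n,\theta,\Lambda_{k-1}$. Put the origin in the relative interior of $\sigma$. The projection of each $\tau\supset\sigma$ to $N_\sigma$ generates a simplicial cone $Q_\tau$, with unit generators $e_a$, $a\in\tau\setminus\sigma$. These cones cover $N_\sigma$ and meet along common faces. By fatness, the generators of each $k$-dimensional cone have determinant at least $1/C$ in absolute value. In particular the number of cones is at most $C$. This gives $\|\psi^\pm_\sigma\|\le C$ and $0\le\psi_\sigma^+-\psi_\sigma^-\le C\delta_{k-1}$.

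Each $z\in N_\sigma$ is uniquely a sum $\sum z_ae_a$ with $z_a\ge0$, where the nonzero terms belong to a single cone. The functions $z\mapsto z_a$ are $C$-Lipschitz. Fix $a$ and let $\sigma'=\sigma\cup\{a\}$. We show that
\begin{equation}\label{eq:compare}
|\psi_\sigma^\pm(z)-\varphi_{\sigma'}^\pm(\pi_{\sigma'}z)|\le Ce^{-|z|/C}\qquad\text{if }z_a>|z|/(2k).
\end{equation}
For $\tau\supsetneq\sigma$, let $\bar z=z-\pi_\tau z$ be the projection of $z$ to the span of $Q_\tau$. By \eqref{eq:induction}, it suffices to show that $|z-\bar z|\ge z_a/C-C$ whenever $\tau$ contributes to the difference in \eqref{eq:compare}.

Suppose $a\notin\tau$. Then $\tau$ occurs only in $\psi^\pm_\sigma$, and its term vanishes unless $\bar z\in Q_\tau$. In that case $\bar z_a=0$, so $|z-\bar z|\ge z_a/C$.

Suppose $a\in\tau$. The terms of $\tau$ in $\psi^\pm_\sigma$ and in $\varphi^\pm_{\sigma'}$ differ only by the factor $\zeta(\ell_a^\tau(z))$. So they agree unless $\bar z\in Q_\tau+\R e_a$ and $\ell_a^\tau(\bar z)<1$. The sets $Q_{\tau'}+\R e_a$, for $\tau'\supset\sigma'$, are the preimages of the cones in $N_{\sigma'}$. Hence they cover $N_\sigma$, and the coefficient of $e_a$ on each of them defines a $C$-Lipschitz function $\mu$ on $N_\sigma$. We have $\mu(z)=z_a$, while $\mu(\bar z)=\ell_a^\tau(\bar z)/\ell_a^\tau(e_a)\le C$. This proves \eqref{eq:compare}.

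Given $y$ with $|y|\ge C$, choose $a$ with $y_a\ge|y|/k$. Then \eqref{eq:compare} applies at $x/\sqrt t$ for all $(x,t)\in B_1(y)\times(1,2)$. By Lemma \ref{lem:calculus}(1),
$$[\psi_\sigma^\pm-\varphi_{\sigma'}^\pm\circ\pi_{\sigma'}](y)\le Ce^{-|y|/C}.$$
The inequalities \eqref{eq:pair} are preserved by composition with an orthogonal projection. So Lemma \ref{lem:calculus}(2) shows that $\psi^\pm_\sigma$ is a $(C,\eps_0)$-pair at infinity. If $\sigma\not\subset\p P$, then every $\varphi_{\sigma'}^\pm$ equals $1$, and \eqref{eq:compare} gives the last assertion.
\end{proof}

We now fix the constants. Going up in $k$, put
$$\Lambda_k=\Lambda_{k-1}+\tilde\Lambda_k+\Lambda'(k,\tilde\Lambda_k).$$
These numbers depend only on $n$ and $\theta$. Let $\delta_n>0$ be small, to be specified in terms of $n,\theta,\Lambda_n$. Going down in $k$, choose $0<\delta_{k-1}\le\delta_k$ with
$$\tilde\Lambda_k\delta_{k-1}\le\delta'(k,\tilde\Lambda_k,\delta_k),$$
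and put $\eps_0=\delta_0$. By the Claim, Proposition \ref{prop:filling} applies at every simplex of $\p P$, and the induction is complete. From now on $C$ depends only on $n,\theta,\Lambda_n$.

Choose a point $p_\tau$ in each simplex, and define
$$\Phi^\pm(x,t)=-\sqrt t+\sqrt t\sum_{\tau\subset P}v_\tau^\pm\Big(\frac{\pi_\tau(x-p_\tau)}{\sqrt t}\Big)\prod_{a\in\tau}\zeta\Big(\frac{\ell_a^\tau(x)}{\sqrt t}\Big),$$
where the product is omitted if $\tau$ is a vertex. On the support of the term of $\tau$ we have $|\pi_\tau(x-p_\tau)|=\dist(x,\tau)$. By \eqref{eq:induction} and interpolation, at a positive distance from $\tau$ this term and its derivatives up to order three vanish faster than any power of $t$.

Let $p$ lie in the relative interior of $\sigma\subset P$. For $\tau\supset\sigma$, the factors with $a\in\sigma$ equal $1$ near $p$ when $t$ is small. Hence, in a neighborhood of $p$,
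\begin{equation}\label{eq:local}
\Phi^\pm(x,t)=\hat\varphi_\sigma^\pm(\pi_\sigma(x-p),t)+O(t^\infty),
\end{equation}
together with three derivatives. Outside any neighborhood of $P$ we have $\Phi^\pm=-\sqrt t+O(t^\infty)$ uniformly. By compactness there is $T>0$, depending on $\cT$, such that on $\R^n\times(0,T]$ the functions $\Phi^\pm$ satisfy hypothesis (1) of Lemma \ref{lem:between} with $\Lambda=C$, and
$$0\le\Phi^+-\Phi^-\le C\delta_n\sqrt t,\qquad\pm\cP[\Phi^\pm]\ge\frac{\eps_0}{2\sqrt t}\ \text{ where }\Phi^\pm=0 .$$

Let $g_t$ be the mollification of $g$ at scale $\sqrt t$ with an even, compactly supported kernel. Since $\Lip(g-\mathrm{id})\le\eps$,
$$t^{-1/2}|g_t-g|+|Dg_t-I|+t^{1/2}\big(|D^2g_t|+|\p_tg_t|\big)+t|D^3g_t|\le C\eps .$$
Put $\Psi^\pm(x,t)=\Phi^\pm(g_t(x),t)$. For small $\eps$, the chain rule shows that $\Psi^\pm$ satisfy hypothesis (1) with a larger $C$, and that
$$\pm\cP[\Psi^\pm]\ge\frac{\eps_0/2-C\eps}{\sqrt t}\qquad\text{where }\Psi^\pm=0 .$$
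We take $\delta_n$ so small that hypothesis (2) holds. This determines $\eps_0$. We then take $\eps$ so small that hypothesis (3) holds. Both choices depend only on $n$ and $\theta$.

Lemma \ref{lem:between} gives a flow of $c\sqrt t$-regular domains $\Omega_t$. Let $K=g^{-1}(P)$. By \eqref{eq:local} and the line after it, any closed subset of the interior of $K$ lies in the interior of $\Omega_t$ for small $t$, and any closed set disjoint from $K$ is disjoint from $\Omega_t$ for small $t$. Since $\p K$ has measure zero and is approached from both sides, the flow starts from $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K=f(P)$, and let $Q$ be a cube containing $P$ in its interior. After a subdivision, $Q$ is a subcomplex of the triangulation. A finite complex has arbitrarily fine subdivisions whose simplices are $\theta_0$-fat for a fixed $\theta_0>0$; see \cite[Section 9]{Munkres}. Take a sequence of them, and let $f_j$ be the piecewise affine map which agrees with $f$ at the vertices of the $j$-th subdivision. By fatness and the uniform continuity of $Df$ on each original simplex, $Df_j-Df\to0$ in $L^\infty(Q)$. As $Q$ is convex, $\Lip(f_j-f)\to0$.

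So $f_j\circ f^{-1}-\mathrm{id}$ has Lipschitz constant tending to zero on $f(Q)$. By Kirszbraun's theorem it extends to a map $g_j-\mathrm{id}$ on $\R^n$ with the same constant. The maps $f_j=g_j\circ f$ are uniformly bi-Lipschitz for large $j$. They therefore carry the subdivisions to complexes which are $\theta$-fat, with $\theta$ independent of $j$. We have $K=g_j^{-1}(f_j(P))$, and Theorem \ref{thm:uniform} applies as soon as $\Lip(g_j-\mathrm{id})\le\eps(n,\theta)$. This gives the flow.

It remains to prove the two convergence statements. Comparison with spheres shows that $M_t$ lies within $\sqrt{2nt}$ of $\p K$. Let $p$ be a point of an open $(n-1)$-dimensional face, and let $x_i\in M_{t_i}$ with $x_i\to p$ and $t_i\to0$. Rescale parabolically about $(x_i,0)$ by the factor $t_i^{-1/2}$. By regularity, a subsequence converges smoothly with multiplicity one to a flow of domains which starts from a half-space with normal $\nu(p)$. Comparison with large spheres shows that this flow is static. So the outward normal of $M_{t_i}$ at $x_i$ tends to $\nu(p)$. It follows that near $p$, for small $t$, each line parallel to $\nu(p)$ crosses $M_t$ exactly once. Since $p$ was arbitrary, the resulting graphs converge locally in $C^1$.

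Finally, let $U_r$ be the $r$-neighborhood of the union of the lower dimensional faces. By the $c\sqrt t$-regularity, for $\sqrt t$ small compared with $r$,
$$\cH^{n-1}(M_t\cap U_r)\le\frac C{\sqrt t}\,\big|\{x\in U_{2r}:\dist(x,\p K)\le C\sqrt t\}\big|\le C_Kr .$$
The last inequality is clear for $P$, and passes to $K$ because $f$ is bi-Lipschitz. Letting $t\to0$ and then $r\to0$ gives the convergence of the area measures.
\end{proof}

\section{Non-smoothness of the outer flow}\label{sec:outer}
Recall that a \textbf{weak set flow} is a closed subset of space-time which stays disjoint from every compact smooth mean curvature flow from which it is initially disjoint. The \textbf{level set flow} $F_t(K)$ is the largest weak set flow whose initial set lies in $K$. We use the following facts.

\begin{prop}\label{prop:levelset}\leavevmode
\begin{enumerate}
\item (See \cite{ES,IlmanenMemoir,HW}) The level set flow is monotone in $K$, and it commutes with isometries, parabolic dilations and products with $\R$. The set $F_t(K)\subset\R^n$ lies within $\sqrt{2nt}$ of $K$. Local Hausdorff limits of weak set flows are weak set flows. A line in $\R^3$ vanishes instantly.
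\item (Ilmanen \cite{IlmanenLectures}, Chodosh--Choi--Mantoulidis--Schulze \cite[Theorem 8.21]{CCMS}) If $W\subset\R^3$ is the closed cone over a smooth region of $S^2$, then $F_1(W)$ is a domain bounded by an expander which is smoothly asymptotic to $\p W$.
\item (Angenent--Chopp--Ilmanen \cite{ACI}, Helmensdorfer \cite{Helm}) For large $s$ there is a connected expander asymptotic to the double cone $\{x_1^2+x_2^2=s^2x_3^2\}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:outer}]
Write points of $\R^n$ as $X=(x,z)\in\R^3\times\R^{n-3}$. Let $\Pi$ denote the hyperplane $\{x_3=0\}$, in $\R^3$ or in $\R^n$. With $C_s$ as in the introduction, put
$$s_*=\inf\{s>0:F_1(C_s)\cap\Pi\ne\emptyset\}.$$
By Proposition \ref{prop:levelset}(3), $s_*<\infty$. For $s\le1$ the sets $F_1(C_s)\cap\Pi$ lie in a fixed ball, and $C_s$ decreases to a line as $s\to0$. So $s_*>0$ by Proposition \ref{prop:levelset}(1).

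Choose a smooth function $s:\R\to(s_*/2,2s_*)$, equal to $s_*$ outside $[-\frac12,\frac12]$, such that $s-s_*$ changes sign infinitely often. Define
$$P=C_1\times\R^{n-3}\ \cap\ [-1,1]^n,\qquad f(x,z)=(s(z_1)x_1,\,s(z_1)x_2,\,x_3,\,z),\qquad K=f(P).$$
We can modify $f$ away from $P$ to a diffeomorphism which is linear outside a compact set, by changing the radial stretching of each $(x_1,x_2)$-plane. So $K$ is a curved polyhedron.

\begin{claim}
If $s(\rho)\ne s_*$, then for all small $t$ the set $F_t(K)\cap\Pi\cap\{z_1=\rho\}$ is empty when $s(\rho)<s_*$, and nonempty when $s(\rho)>s_*$.
\end{claim}
\begin{proof}[Proof of Claim]
Suppose the set contains points $(x^i,z^i)$ at times $t_i\to0$. They lie in $\Pi$ and within $\sqrt{2nt_i}$ of $K$, so $|x^i|\le C\sqrt{t_i}$. Rescale parabolically about $(0,z^i)$ by the factor $t_i^{-1/2}$. Every limit of the rescaled initial sets lies in $C_{s(\rho)}\times\R^{n-3}$. By Proposition \ref{prop:levelset}(1), $F_1(C_{s(\rho)})$ meets $\Pi$. Hence $s(\rho)\ge s_*$, which proves the first assertion.

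Now let $s(\rho)>s_*$, and choose $s_*<s'<s''<s(\rho)$. Let $W$ be a cone over a smooth region, symmetric across $\Pi$, with $C_{s'}\subset W\subset C_{s''}$. By Proposition \ref{prop:levelset}(2), $E=F_1(W)$ is a $c$-regular domain for some $c>0$. It is symmetric across $\Pi$ and meets $\Pi$. The boundary of a symmetric domain is orthogonal to $\Pi$ wherever they meet, so some $y_0\in\Pi$ is interior to $E$. Let $\eta$ be a smooth truncation of the signed distance to $\p E$, with $|\eta|\le1$. Then $\|\eta\|\le C$, and on $\{|\eta|\le1/C\}$ we have $|D\eta|=1$ and $|\cN[\eta]|\le C|\eta|$.

Let $p=(0,z^0)$ with $z^0=(\rho,0,\dots,0)$. Choose $r>0$ with $(W\times\R^{n-3})\cap\overline{B_r(p)}\subset K$. For a large constant $B$ and $0<t\le r^2$, put
$$q=B+\frac{|X-p|^2-r^2}{2r\sqrt t},\qquad w=\sqrt t\,e^q,\qquad\Phi(X,t)=\hat\eta(x,t)-w .$$
Where $\Phi\ge0$ we have $q\le0$. There $|X-p|<r$ and $\p_tq=(B-q)/(2t)\ge B/(2t)$, so that
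$$|Dw|\le\frac w{\sqrt t},\qquad|D^2w|\le\frac{Cw}t,\qquad\p_tw\ge\frac{Bw}{2t}.$$
Consider a zero of $\Phi$, and a unit vector $m$ of which $D\Phi$ is a multiple. After scaling, Lemma \ref{lem:calculus}(4) gives $\cP_m[\hat\eta]\le Cw/t$, with $C$ independent of $B$. So $\cP_m[\Phi]<0$ for large $B$.

By \eqref{eq:heat}, a compact smooth flow cannot have a first contact with $\{\Phi\ge0\}$ at a positive time. The closure of this set is therefore a weak set flow, and its initial set lies in $(W\times\R^{n-3})\cap\overline{B_r(p)}\subset K$. Hence $\{\Phi(\cdot,t)\ge0\}\subset F_t(K)$. At the point $(\sqrt t\,y_0,z^0)$ we have $q\to-\infty$ as $t\to0$, while $\eta(y_0)>0$. So this point lies in $F_t(K)$ for small $t$.
\end{proof}

Apply the Claim to finitely many values of $\rho$ at which the signs of $s-s_*$ alternate. It shows that the number of components of $F_t(K)\cap\Pi$ tends to infinity as $t\to0$.

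Suppose $F_t(K)$ were a smooth flow on $(0,T]$. These domains are symmetric across $\Pi$, so their boundaries meet $\Pi$ orthogonally. The sections $F_t(K)\cap\Pi$ would then be mutually isotopic compact manifolds with boundary. Their number of components would be finite and independent of $t$, a contradiction.
\end{proof}

\end{document}
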